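\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amscd}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fact}[Thm]{Fact}

\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand\de{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Conf}{\mathrm{Conf}}

\title{The Fulton MacPherson compactification and the Kervaire sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The purpose of this note is to prove that the fourth stage of embedding calculus distinguishes the Kervaire sphere from the standard sphere whenever the two are not diffeomorphic. More generally, a finite stage is a complete diffeomorphism invariant of simply connected closed manifolds of dimension $d\geq 5$, $d\not\equiv 3 \pmod 4$.

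The first exotic spheres detected by embedding calculus were found in \cite{KK}. For $d\not\equiv 1\pmod 4$ the exotic spheres detected by a finite stage were determined in \cite{KKM}: they are those that bound no parallelisable manifold. We settle the remaining case $d\equiv 1\pmod 4$. The answer is different there, as every exotic sphere is detected. In the other dimensions our theorem rests only on the vanishing of a normal invariant. This is close to the Atiyah duality of \cite{KKM}, and we do not claim it as new.

The method comes from Salvatore's proof \cite{SalW} that the Fulton MacPherson operad is isomorphic to its $W$-construction. In each arity the structure on the boundary is dictated by the lower arities, and an equivariant collar carries it inwards. We apply this induction to normal invariants. Surgery on the operad itself is studied in \cite{CMS}.

\medskip

All manifolds are smooth. Let $F$ be the Fulton MacPherson operad of $\R^d$, without arity zero, and let $F^{\fr}(k)=F(k)\times O(d)^k$ be its framed version. For a closed Riemannian $d$-manifold $M$ we write $M[k]$ for the Fulton MacPherson compactification of the ordered configuration space $\Conf_k(M)$. It is a compact manifold with faces, with a free action of $\Sigma_k$ and a projection to $M^k$. Adding an orthonormal frame at each of the $k$ points gives a space $M^{\fr}[k]$ with a free action of $G_k=O(d)\wr\Sigma_k$. For $k\geq 1$ these spaces form a right $F^{\fr}$-module $M^{\fr}$. We put
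$$X_k(M)=M[k]/\Sigma_k=M^{\fr}[k]/G_k .$$
We need the usual description of the strata \cite{Sal,Sinha}.

\begin{Fact}\label{strata}
For a partition $P$ of $\{1,\dots,k\}$ into $j$ blocks, the module structure identifies
$$M[P]=M^{\fr}[j]\times_{O(d)^j}\prod_{A\in P}F(|A|)$$
with a closed stratum of $M[k]$. The faces are the $M[P]$ for which exactly one block has more than one element. The parts of the bundles $M[P]\to M[j]$ lying over $\Conf_j(M)$ are disjoint and cover $M[k]$. A non-empty intersection of faces is a subbundle of some $M[P]$ with $j<k$, whose fibre is a closed stratum of $\prod_A F(|A|)$. The pattern of intersections does not depend on $M$.
\end{Fact}

Embedding calculus is defined in terms of discs instead. Consider the topological category of disjoint unions of at most $K$ copies of $\R^d$ and smooth embeddings. The manifold $M$ gives a presheaf $\Emb(-,M)$ on it, and $T_K\Emb(M,N)$ is the derived space of maps $\Emb(-,M)\to\Emb(-,N)$, see \cite{BW}. Evaluating on one disc and passing to homotopy orbits of $O(d)$, a point of this space gives an \emph{underlying map} $M\to N$. The two descriptions are compared in \cite{Sal,Tur}, with the following consequence.

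\begin{Fact}\label{compare}
For closed $d$-manifolds $M$ and $N$, a point of $T_K\Emb(M,N)$ determines a derived map $M^{\fr}\to N^{\fr}$ of right $F^{\fr}$-modules truncated at arity $K$, with the same underlying map up to homotopy.
\end{Fact}

\begin{Thm}\label{main}
Let $M$ and $N$ be simply connected closed manifolds of dimension $d\geq 5$. Suppose that $N$ is $r$-connected, with $1\leq r\leq d-1$, and put $K=d+3-r$. Let $f:M\to N$ be the map underlying a point of $T_K\Emb(M,N)$.
\begin{enumerate}
\item If $d\not\equiv 3\pmod 4$, then $f$ is homotopic to a diffeomorphism.
\item If $d\equiv 3\pmod 4$, then $M$ is diffeomorphic to $N\#\Sigma$, for a homotopy sphere $\Sigma$ that bounds a parallelisable manifold.
\end{enumerate}
In particular $T_4\Emb(\Sigma,S^d)$ is empty for every exotic sphere $\Sigma$ of dimension $d\equiv 1\pmod 4$.
\end{Thm}

The last assertion is the case $r=d-1$. It applies to the Kervaire sphere in all dimensions $d\equiv 1\pmod 4$ other than $1,5,13,29,61,125$, since this sphere is then exotic \cite{HHR}.

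Here is the plan of the proof. A point of $T_K\Emb(M,N)$ gives homotopy equivalences $M[k]\to N[k]$, which on each face are pulled back from a lower arity. Using collars we glue their normal invariants into a single one, defined on the space of subsets of $N$ with at most $K$ elements. That space is highly connected, and a null-homotopy of $N$ inside it gives a normal cobordism $V$ from $f$ to the identity. The boundary of $X_2(N)$ is a bundle over $N$ with fibre $\R P^{d-1}$. We show that the pull-back of $V$ to this bundle has Kervaire invariant zero. Since $\chi(\R P^{d-1})=1$ for odd $d$, so has $V$.

We begin with a form of the collar lemma of \cite{SalW} that keeps track of smoothness. Our manifolds with corners are quotients of manifolds with faces by free actions of finite groups, and conditions on faces are understood upstairs. A map defined on a boundary is called smooth if it is smooth on each face. A \emph{boundary function} is a smooth function, positive on the interior, that in each chart is a positive smooth multiple of the product $x_1\cdots x_l$ of the boundary coordinates. Such functions exist by a partition of unity.

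\begin{Lem}\label{collar}
Let $X$ and $X'$ be manifolds with corners with compact boundary.
\begin{enumerate}
\item If $\rho$ is a boundary function and $\varepsilon>0$ is small, then near $\de X$ the level $\rho=\varepsilon$ is regular, and $\{\rho\leq\varepsilon\}$ is a topological collar $\de X\times[0,1]$.
\item Given a smooth bundle over $X$ whose fibre has no boundary, any smooth section over $\de X$ extends smoothly to a neighbourhood of $\de X$.
\item A homeomorphism $\iota:\de X'\to\de X$ that carries each face diffeomorphically onto a face extends to a diffeomorphism between neighbourhoods of the boundaries.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose a compactly supported vector field $v$ on $X$ pointing strictly inwards along every face. Its flow gives a topological collar. In a chart where $\rho=ux_1\cdots x_l$ we have $v(\log\rho)=v(\log u)+\sum_i v(x_i)/x_i$, and this is positive near $\de X$. So $\rho$ is strictly increasing along the flow lines there, which proves (1).

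For (2) consider first a vector bundle. In a chart, let $p_S$ set the boundary coordinates indexed by $S$ equal to zero. Then
$$\sum_{\emptyset\neq S\subseteq\{1,\dots,l\}}(-1)^{|S|+1}\,s\circ p_S$$
is a smooth extension of the section $s$. We patch these extensions by a partition of unity. The general case follows by a fibrewise embedding into a vector bundle and a fibrewise tubular retraction.

For (3), the flow of $v$ embeds $X$ in its own interior. So we may regard $X$ as a codimension zero submanifold of a manifold $X^+$ without boundary, and extend $v$ to $X^+$. By (2), $\iota$ extends near $\de X'$ to a smooth map $\iota_0$ into $X^+$. Take a boundary function $\rho'$ on $X'$. For $\lambda\geq 0$ let $\iota_\lambda(x)$ be obtained from $\iota_0(x)$ by flowing along $v$ for time $\lambda\rho'(x)$. This map still extends $\iota$.

Let $x_1,\dots,x_l$ and $y_1,\dots,y_l$ be corresponding boundary coordinates at $x\in\de X'$ and at $\iota(x)$. Then $y_i\circ\iota_\lambda=u_ix_i$ for smooth functions $u_i$. If $l\geq 2$ then $u_i(x)>0$ for all $\lambda$, as one sees by restricting to another face through $x$. If $l=1$ then $u_1(x)$ is an affine function of $\lambda$ with positive slope. The subsets of $\de X'$ on which all $u_i$ are positive are therefore open, increase with $\lambda$, and cover $\de X'$. By compactness one of them is all of $\de X'$. For that $\lambda$ the map $\iota_\lambda$ is a local diffeomorphism from $X'$ to $X$ at every boundary point. It is bijective on the compact boundaries, so it is a diffeomorphism between neighbourhoods of them.
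\end{proof}

We represent normal invariants by the following objects, which can be pulled back along any continuous map.

\begin{Def}
A \emph{cocycle} on a compact space $Y$ consists of a subbundle $\zeta\subset Y\times\R^q$ of some rank $L$ and a fibrewise pointed map
$$t:Y\times S^L\to S^\zeta$$
to the fibrewise one-point compactification of $\zeta$. Its \emph{zero set} is the preimage $Z\subset Y\times\R^L$ of the zero section. To \emph{stabilise} is to increase $q$, or to add a trivial summand to $\zeta$ and suspend $t$. If $Y$ is a manifold with corners, the cocycle is \emph{regular} when $\zeta$ is smooth, $t$ is smooth near $Z$, and $t$ is transverse to the zero section over every stratum of $Y$.
\end{Def}

The zero set of a regular cocycle is a compact manifold with corners of the same dimension as $Y$, whose faces are the preimages of the faces of $Y$. The derivative of $t$ identifies its normal bundle in $Y\times\R^L$ with the pull-back of $\zeta$. So $Z\to Y$ is a normal map, of degree one if $t$ has degree $\pm1$ on the fibres. The next lemma is Sullivan's construction of the normal invariant \cite{Br}, carried out relative to a boundary with corners.

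\begin{Lem}\label{extend}
Let $g:(X',\de X')\to(X,\de X)$ be a homotopy equivalence of pairs between compact manifolds with corners of the same dimension. Let $(\zeta,t)$ be a cocycle on $\de X$ that is regular on each face. Let $a:\de X'\to\R^L$ be such that $(g,a)$ is a homeomorphism from $\de X'$ onto the zero set, and a diffeomorphism face by face. Then, after stabilising and changing $g$ by a homotopy relative to $\de X'$, the cocycle extends to a regular cocycle on $X$, and $a$ extends so that $(g,a)$ is a diffeomorphism from $X'$ onto its zero set.
\end{Lem}

\begin{proof}
We first extend over a collar. By Lemma \ref{collar}(2) the bundle $\zeta$, seen as a map to a Grassmannian, extends smoothly near $\de X$. Let $t_0$ be a continuous pointed extension of $t$ over a neighbourhood of $\de X$. Let $t_1$ be a smooth extension defined near the given zero set, obtained from the formula in the proof of Lemma \ref{collar}(2). Interpolate between the two by a cut-off function, so as to get $t_1$ near that zero set. By compactness the result is regular over a small open neighbourhood $U$ of $\de X$. By Lemma \ref{collar}(3), after shrinking $U$, the map $(g,a)$ on $\de X'$ extends to a diffeomorphism $(g_1,a)$ from a neighbourhood of $\de X'$ onto the zero set over $U$.

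If $\rho$ is a boundary function on $X$, then $\rho g_1$ is one near $\de X'$. So $C=\{\rho\leq\varepsilon\}$ and $C'=g_1^{-1}(C)$ are collars for small $\varepsilon$. On a slightly larger collar $g$ and $g_1$ are homotopic relative to $\de X'$, because that collar deforms onto $\de X'$. Extend this homotopy to $X'$, push the image of the rest of $X'$ off $C$, and approximate by a smooth map. We may thus assume that $g$ is smooth, that $g=g_1$ near $C'$, and that $g^{-1}(C)=C'$. From now on nothing is changed near $C$ and $C'$, except by stabilisation.

Extend $a$ to $X'$, adding coordinates that vanish near $C'$, so that $(g,a):X'\to X\times\R^L$ is an embedding. Near $C'$ the derivative of $t$ identifies its normal bundle $\eta$ with $g^*\zeta$. Since $g:(X',C')\to(X,C)$ is a homotopy equivalence of pairs, $\zeta$ extends over $X$ in such a way that this identification extends over $X'$. We take both extensions smooth.

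On a tubular neighbourhood of the embedded $X'$ there is now a tautological section of the pull-back of $\zeta$. It vanishes on $X'$, and its normal derivative is the identification $\eta\cong g^*\zeta$. Patch it with $t$ by a cut-off function, keeping $t$ over a neighbourhood of $C$. The two sections have the same normal derivative, so the result vanishes only on $X'$ in a thin closed tube $T$. Finally, inversion identifies the complement of the zero section in $S^\zeta$ with the vector bundle $\zeta$. By Tietze's theorem our map extends from $(C\times S^L)\cup T\cup(X\times\infty)$ to $X\times S^L$ without further zeros.
\end{proof}

For the rest of the proof we fix $M$, $N$, $K$ and a point of $T_K\Emb(M,N)$ as in Theorem \ref{main}. Note that $K\geq 4$.

Let $R_k(N)$ be the space of non-empty subsets of $N$ with at most $k$ elements, topologised as a quotient of $N^k$. Remembering only the set of locations of the points defines a map $q_k:X_k(N)\to R_k(N)$. We use the same name for its lift to $N[k]$, and likewise for $M$.

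In arity one $X_1(N)=R_1(N)=N$. In arity two $X_2(N)$ is a manifold with boundary the projective bundle $\PP(TN)$, and the symmetric square $R_2(N)$ is obtained by projecting this boundary to $N$. In general
\begin{equation}\label{push}
R_k(N)=R_{k-1}(N)\cup_{\de X_k(N)}X_k(N),
\end{equation}
since the natural map from right to left is a continuous bijection from a compact space to a Hausdorff space. On a stratum $N[P]$ the map $q_k$ is the bundle projection to $N[j]$ followed by $q_j$.

\begin{Prop}\label{strict}
There is a map of $K$-truncated modules $f^{\fr}:M^{\fr}\to N^{\fr}$ whose underlying map is homotopic to $f$. The induced maps
$$f_k:(X_k(M),\de X_k(M))\to(X_k(N),\de X_k(N)),\qquad k\leq K,$$
are homotopy equivalences of pairs. Any $G_k$-equivariant homotopy of $f^{\fr}_k$ relative to the boundary extends to a homotopy of module maps that is constant in lower arities.
\end{Prop}

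\begin{proof}
By Fact \ref{strata}, a module map out of $M^{\fr}$ is a sequence of $G_k$-maps, the $k$-th of which is prescribed on $\de M^{\fr}[k]$ by the earlier ones. The pair $(M^{\fr}[k],\de M^{\fr}[k])$ is a principal $G_k$-bundle over a compact manifold and its collared boundary, hence a relative free $G_k$-cell complex. By induction on $k$, the module $M^{\fr}$ has the lifting property against trivial fibrations, and homotopies extend as stated. This cofibrancy is also proved in \cite{Sal,Tur}. All modules are fibrant, so the derived map of Fact \ref{compare} is represented by an actual map $f^{\fr}$.

Next we show that $f$ is a homotopy equivalence. A tubular neighbourhood of the diagonal gives a homotopy pushout square
$$\begin{CD}
S(TM) @>>> \Conf_2(M)\\
@VVV @VVV\\
M @>>> M\times M .
\end{CD}$$
This square is obtained from the $2$-truncated presheaf $\Emb(-,M)$ by taking homotopy orbits: the top map inserts two discs into one, and the right hand map forgets either disc. So it maps to the square of $N$, by $f\times f$ in the lower right corner and by a fibrewise equivalence on the sphere bundles. Thom classes are preserved up to sign, and hence the diagonal classes satisfy $(f\times f)^*\Delta_N=\pm\Delta_M$. Over any field, the slant products of $\Delta_M$ with homology classes give all of $H^*(M)$. Thus $f^*$ is onto. In particular $f$ has non-zero degree in that field, and $f^*$ is also injective. As $M$ and $N$ are simply connected, $f$ is a homotopy equivalence.

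Now let $k\geq2$, and assume that $M[j]\to N[j]$ is a homotopy equivalence for $j<k$. On each intersection of faces, $M[k]\to N[k]$ is a map of bundles over one of these equivalences and a homeomorphism on the fibres. By the gluing lemma it is an equivalence on the whole boundary. Both manifolds are simply connected and have non-empty boundary, so the map has degree $\pm1$ and is onto in integral homology. By Lefschetz duality, $H_*(M[k])$ is the cohomology of $M^k$ relative to the fat diagonal, which depends only on the homotopy type of $M$. A surjection between isomorphic finitely generated abelian groups is bijective. So $M[k]\to N[k]$ is a homotopy equivalence of pairs, and the same holds for the quotients by the free actions of $\Sigma_k$.
\end{proof}

We can now glue the normal invariants of the $f_k$. That a map which is a bundle map transversally to the strata has a normal invariant on the whole stratified space is an idea of Browder and Quinn \cite{BQ}.

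\begin{Prop}\label{glue}
After a homotopy of $f^{\fr}$, there are a cocycle $(\zeta,t)$ on $R_K(N)$ and a map $a:R_K(M)\to\R^L$ with the following property. For each $k\leq K$ the cocycle $q_k^*(\zeta,t)$ on $X_k(N)$ is regular, and $(f_k,aq_k)$ is a diffeomorphism from $X_k(M)$ onto its zero set. The map $t$ has degree $\pm1$ on each fibre.
\end{Prop}

\begin{proof}
We construct the cocycle on $R_k(N)$ and the map $a$ on $R_k(M)$ by induction on $k$, arranging also that $f_j^{\fr}$ is smooth for $j\leq k$. Suppose that this has been done for $k-1$. Pulling back along $q_k$ gives a cocycle on $\de N[k]$ and a map $aq_k$ on $\de M[k]$. For $k=1$ these boundaries are empty. We check the hypotheses of Lemma \ref{extend}.

Let $P$ have $j<k$ blocks. The cocycle on $N[P]$ is pulled back from $N[j]$. The projection $N[P]\to N[j]$ maps each stratum submersively to a stratum, so this cocycle is regular. By induction its zero set is $M[j]\times_{N[j]}N[P]$. Since $f_j^{\fr}$ is a smooth map of principal bundles, the module map identifies this fibre product diffeomorphically with $M[P]$. The identification is given by $(f_k,aq_k)$, lifted to $M[k]$.

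The map $M[j]\to N[j]$ is the projection of the zero set of a regular cocycle, so the preimage of $\Conf_j(N)$ is $\Conf_j(M)$. By the disjoint decomposition in Fact \ref{strata}, the identifications for the various $P$ therefore give a bijection from $\de M[k]$ to the zero set over $\de N[k]$. It is a $\Sigma_k$-equivariant homeomorphism, and a diffeomorphism on each face.

We apply Lemma \ref{extend} to $f_k$, stabilising on all of $R_{k-1}(N)$ when required. By \eqref{push} the resulting extensions define a cocycle on $R_k(N)$ and a map $a$ on $R_k(M)$. Lift the homotopy of $f_k$ to the principal $G_k$-bundles, relative to the boundary. The new $f_k^{\fr}$ covers a smooth map, so it is a section of a smooth bundle over $X_k(M)$ with fibre $G_k$, and it is smooth on the boundary. By Lemma \ref{collar}(2) and smooth approximation it is homotopic, relative to the boundary, to a smooth section. Proposition \ref{strict} extends both homotopies to the higher arities, and this completes the induction.

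Over a regular value of $f_1$ the degree of $t$ is, up to sign, the degree of $f_1$. Since $R_K(N)$ is connected, $t$ has degree $\pm1$ on all fibres.
\end{proof}

Let $R$ be obtained from $R_K(N)$ by attaching an interval at one of its ends, and call the free end $*$. We extend the cocycle over the interval by a homotopy from a map of degree $\pm1$ to a linear isomorphism. Pulling back along a constant map $Y\to\{*\}$ then gives the identity normal map of $Y$.

\begin{Prop}\label{ran}
There is a homotopy $h:N\times[0,1]\to R$ from the inclusion of $N=R_1(N)$ to the constant map at $*$. The map
$$\bar h:R_2(N)\cup_N \mathrm{Cone}(N)\to R$$
defined by the inclusion and by $h$ is zero on reduced cohomology with coefficients in $\Z/2$.
\end{Prop}

\begin{proof}
The space of non-empty subsets with at most $K$ elements of an $r$-connected cell complex is $(r+K-2)$-connected \cite{Tuf,MS}. So $R$ is $(d+1)$-connected. This gives $h$, and proves the second assertion in degrees at most $d+1$.

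From now on the coefficients are $\Z/2$. In degrees greater than $d+1$ the cohomology of $R_2(N)\cup_N\mathrm{Cone}(N)$ injects into that of $R_2(N)$. Since $K\geq4$, it suffices to show that $R_2(N)\to R_4(N)$ is zero on homology in positive degrees. This is an instance of a classical property of the diagonal of a symmetric square, and we give a direct proof.

By Thom's theorem a class of degree $j>0$ is represented by a map $u:B\to R_2(N)$ from a closed $j$-manifold. The formula $\{x,y\}\mapsto u(x)\cup u(y)$ defines a map $X_2(B)\to R_4(N)$. On the boundary it is $u\pi$, where $\pi:\PP(TB)\to B$ is the projection. Let $w\in H^1(X_2(B))$ classify the double cover $B[2]$, and consider
$$z=w^{j-1}\cap[\PP(TB)]\in H_j(\PP(TB)).$$
This class dies in $X_2(B)$, because the fundamental class of the boundary does. Moreover $\pi_*z=[B]$, because $w^{j-1}$ is non-zero on each fibre $\R P^{j-1}$. Hence $u_*[B]=0$ in $H_j(R_4(N))$.
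\end{proof}

The cocycle $h^*(\zeta,t)$ on $N\times[0,1]$ is regular on both ends. Deform it relative to the ends into a regular cocycle. Its zero set is a normal cobordism
$$p:V\to N\times[0,1]$$
from $f_1:M\to N$ to the identity of $N$. To study it we use the following results of surgery theory, for which see \cite[Chapters II, III, V]{Br}, \cite{RS} and \cite[\S13]{Wall}. The third one is Sullivan's product formula.

\begin{Fact}\label{surgery}
Let $g:Z\to Y$ be a degree one normal map of compact $n$-manifolds, not necessarily orientable, that is a homotopy equivalence on the boundary. For $n$ even it has a Kervaire invariant $c(g)\in\Z/2$.
\begin{enumerate}
\item The invariant vanishes on homotopy equivalences, and is preserved by normal cobordisms relative to the boundary. For closed manifolds it is also preserved by normal bordisms in which the target varies.
\item It is additive when $Y$ is cut in two along a hypersurface over which $g$ is a homotopy equivalence of pairs.
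\item If $B$ is closed of even dimension, then $c(g\times\id_B)=\chi(B)\,c(g)$.
\item Let $Y$ be simply connected and $n\geq6$. If $n$ is odd, then $g$ is normally cobordant relative to the boundary to a homotopy equivalence. If $n\equiv2\pmod4$, this holds exactly when $c(g)=0$. For any even $n$, if $\de Y\neq\emptyset$, it holds after boundary connected sum with a suitable normal map $Q\to D^n$, where $Q$ is parallelisable and $\de Q$ is a homotopy sphere.
\end{enumerate}
\end{Fact}

\begin{Prop}\label{arf}
If $d\equiv1\pmod4$, then $c(p)=0$.
\end{Prop}

\begin{proof}
Write $X=X_2(N)$ and $E=\de X=\PP(TN)$, with projection $\pi:E\to N$. Let $p_E:V_E\to E\times[0,1]$ be the pull-back of $p$ along $\pi\times\id$. It is a normal map of dimension $2d$ and a homotopy equivalence on the boundary.

We first check that $c(p_E)=c(p)$. Choose $g:Q\to D^{d+1}$ as in Fact \ref{surgery}(4), so that the boundary connected sum of $p$ and $g$ is normally cobordant, relative to the boundary, to a homotopy equivalence. Then $c(g)=c(p)$. The target of this sum is again $N\times[0,1]$, and we pull the whole cobordism back along $\pi\times\id$. The bundle is trivial over the disc, so Fact \ref{surgery} gives
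$$0=c(p_E)+c(g\times\id_{\R P^{d-1}})=c(p_E)+\chi(\R P^{d-1})\,c(p).$$
As $d$ is odd, $\chi(\R P^{d-1})=1$.

It remains to prove that $c(p_E)=0$. Consider the closed $2d$-manifold
$$Y=X\cup_E(E\times[0,1])\cup_E X .$$
Define $\gamma:Y\to R$ to be $q_2$ on the first copy of $X$, to be $h\circ(\pi\times\id)$ on the cylinder, and to be constant at $*$ on the second copy of $X$. Deform $\gamma^*(\zeta,t)$ on the cylinder by pulling back the deformation used to define $V$. The cocycle is then regular on all three pieces. By transversality along the two seams we can make it constant in the normal direction near them, without changing the three zero sets up to diffeomorphism.

We obtain a normal map to $Y$. Over the first copy of $X$ it is the homotopy equivalence of pairs $f_2$, by Propositions \ref{strict} and \ref{glue}. Over the cylinder it is $p_E$, and over the second copy of $X$ it is the identity. So its Kervaire invariant is $c(p_E)$.

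On the other hand $\gamma$ factors through $\bar h$. By Proposition \ref{ran} it is zero on reduced mod $2$ cohomology. Thus $\gamma$ and the constant map $Y\to\{*\}\subset R$ have the same characteristic numbers
$$\langle w_{i_1}(Y)\cdots w_{i_s}(Y)\,\gamma^*x,[Y]\rangle,\qquad x\in H^*(R;\Z/2).$$
The space $R$ has the homotopy type of a finite complex by \eqref{push}, so these numbers determine unoriented bordism classes of maps to $R$, see \cite[\S17]{CF}. Hence the two maps are bordant. Pull $(\zeta,t)$ back to a bordism between them, extend over it the deformation already made on $Y$, and make the result regular relative to the boundary. Its zero set is a normal bordism from our normal map to the identity of $Y$. By Fact \ref{surgery}(1) we conclude that $c(p_E)=0$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. If $d$ is even, then $p$ has no surgery obstruction by Fact \ref{surgery}(4). If $d\equiv1\pmod4$, its obstruction vanishes by Proposition \ref{arf}. In both cases surgery relative to the boundary turns $V$ into an $h$-cobordism from $M$ to $N$, with a map to $N$ that restricts to $f_1$ and to the identity. By the $h$-cobordism theorem $f\simeq f_1$ is homotopic to a diffeomorphism. If $d\equiv3\pmod4$, we first take a boundary connected sum at the end $N$, as in Fact \ref{surgery}(4), and obtain an $h$-cobordism from $M$ to $N\#\de Q$. \qed

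\medskip

\begin{Rem}
The connected sum in Theorem \ref{main}(2) cannot be omitted: by \cite{KKM}, for $d\equiv3\pmod4$ no finite stage detects a homotopy sphere bounding a parallelisable manifold. Together with that result, Theorem \ref{main} gives the answer in all dimensions $d\geq5$. An exotic $d$-sphere escapes every finite stage exactly when $d\equiv3\pmod4$ and it bounds a parallelisable manifold. Every other exotic sphere is detected by the fourth stage. We do not decide whether two or three points already detect the Kervaire sphere, nor whether the limit $T_\infty$ detects the spheres that escape the finite stages.
\end{Rem}

\end{document}
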